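\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\mult}{\mathrm{mult}}

\begin{document}

\title[Hilbert schemes of a Kummer surface]{Weak weak approximation on the Hilbert schemes of points of a Kummer surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the Kummer surface of $E \times E$, where $E : y^{2} = x^{3} - x$. The Hilbert scheme $X^{[n]}$ of $n$ points on $X$ is a hyperk\"ahler variety of dimension $2n$. By studying the $\Z[i]$-modules generated by points on the reductions of $E$, we prove that every $X^{[n]}$ satisfies weak approximation away from finitely many places, over every number field containing $\Q(i)$. The excluded primes are bounded in terms of $n$ and the degree of the field.
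\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A basic question about a Diophantine equation is whether its local solutions can be approximated by global ones. The simplest case is the Chinese remainder theorem, which produces a rational number close to prescribed $p$-adic numbers at finitely many primes $p$. A parametrization gives the same conclusion for a conic with a rational point. In general, a smooth projective variety $V$ over a number field $k$, with $V(k) \ne \emptyset$, satisfies \emph{weak weak approximation} if there is a finite set $S$ of places so that $V(k)$ is dense in $\prod_{v \in \Sigma} V(k_{v})$ for every finite set $\Sigma$ of places disjoint from $S$.

This property is much stronger than Zariski density. It implies that $V(k)$ is not thin (Theorem 3.5.7 of \cite{SerreTopics}), and it forces $V$ to be geometrically simply connected (see \cite{CZ}). The familiar examples are rationally connected. The next candidates are simply connected varieties with trivial canonical class, such as K3 surfaces and their higher-dimensional analogues, the hyperk\"ahler varieties. The standard examples of the latter are the Hilbert schemes of points of a K3 surface \cite{Beauville}.

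In 2000, Bogomolov and Tschinkel \cite{BT1} proved that rational points on an elliptic K3 surface are Zariski dense over some finite extension. Hassett and Tschinkel \cite{HT} proved the same for a suitable symmetric power of any K3 surface; see \cite{Gong} for recent work on hyperk\"ahler varieties. In 2009, Skorobogatov \cite{Sk} conjectured that the Brauer--Manin obstruction is the only obstruction to weak approximation on a K3 surface. By the finiteness theorem of \cite{SZ}, this predicts weak weak approximation for every K3 surface with a rational point. The papers \cite{ChenZhang} and \cite{LLZ} study how statements of this kind pass to symmetric powers.

There are also unconditional results on local density. In 2013, Swinnerton-Dyer \cite{SD} proved $2$-adic density on certain diagonal quartic surfaces. Pannekoek \cite{Pan} found a Kummer surface over $\Q$ whose rational points are $p$-adically dense for infinitely many $p$, and an example with simultaneous density at $331$ primes. Very recently, Konstantinou, Navone and Spencer \cite{KNS} proved density at each single prime for the Kummer surface of $E \times E$ with $E : y^{2} = x^{3} - x$. For other Kummer surfaces they obtained simultaneous density at a specially constructed infinite set of primes.

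Here we ask whether any hyperk\"ahler variety of dimension greater than two satisfies weak weak approximation. We know of no earlier example, and we give one in every even dimension. Let $K = \Q(i)$, let $E : y^{2} = x^{3} - x$, and let $X$ be the Kummer surface of $E \times E$. It is the minimal smooth projective model of
\[
  y^{2} = (x_{1}^{3} - x_{1})(x_{2}^{3} - x_{2}).
\]

\begin{theorem}
\label{main}
For every $n \geq 2$ and every number field $k \supseteq \Q(i)$, the Hilbert scheme $X^{[n]}$ satisfies weak weak approximation over $k$.
\end{theorem}

A general point of $X^{[n]}(k_{v})$ is a point of $X$ over an \'etale $k_{v}$-algebra of degree $n$, and this algebra may be ramified. So it would not be enough to know weak weak approximation for $X$ over each number field separately. We need a bound for the excluded primes that does not depend on the discriminant.

\begin{theorem}
\label{uniform}
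For every $d \geq 1$ there is a constant $c(d)$ with the following property. If $[k : \Q(i)] \leq d$ and $\Sigma$ is a finite set of finite places of $k$ with residue characteristics greater than $c(d)$, then $X(k)$ is dense in $\prod_{w \in \Sigma} X(k_{w})$.
\end{theorem}

Complex multiplication is essential to the proof, and we make no claim over $\Q$. A general point of $X$ is represented by a pair $(P,Q)$ of points of $E$. Modulo a prime, $P$ and $Q$ lie in one cyclic $\Z[i]$-module, so the Euclidean algorithm moves $(P,Q)$ to a pair $(T,0)$. These pairs form a rational curve on $X$. The use of endomorphisms to place points of a Kummer surface on rational curves goes back to \cite{BT2} and \cite{Pan}.

We construct a group $\Gamma$ that preserves the closure of $X(k)$, and we show that it acts on the closed points of bounded degree, at all large primes, through independent alternating groups. Alternating groups were used to combine different primes on the Markoff surface by Meiri and Puder \cite{MP}. The passage from points modulo $p$ to $p$-adic points on that surface is treated by Jang \cite{Jang}. We then show that $\Gamma$ can move a point inside one residue disc without disturbing finitely many others. This proves Theorem~\ref{uniform} for tuples of local points that define a closed immersion into the integral model of $X$.

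The remaining tuples contain points that collide modulo a prime or trace out singular branches. In general no automorphism can bring such a tuple close to a smooth rational curve. We remove the collisions and singularities by dividing the points by integers along an elliptic fibration of $X$.

\section{Background}

We write $\OO = \Z[i]$ and fix $d \geq 1$. The letter $\p$ denotes a prime of $\OO$ of residue characteristic $p > c$. Here $c = c(d) \geq 2d+5$ is a constant that will be enlarged finitely many times. In particular, we may assume that finitely many given varieties, morphisms and functions over $K$, depending only on $d$, extend over the completion $\OO_{\p}$. We may also assume that smoothness, \'etaleness, geometric connectedness and non-vanishing persist modulo $\p$. Implied constants depend only on $d$, and $o(1)$ refers to $p \to \infty$.

Let $\F_{\p} = \OO/\p$ and $N = \# \F_{\p}$. When a degree $r \leq d$ is under discussion, we put $q = N^{r}$, and $W$ denotes the unramified extension of $\OO_{\p}$ with residue field $\F_{q}$.

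The surface $X$ has a smooth projective model over $\OO[1/2]$, described in the next section, which we also call $X$. Let $\Omega_{\p,r}$ be the set of closed points of degree $r$ of its fiber over $\F_{\p}$. By the Lang--Weil estimate, $\# \Omega_{\p,r} = (1 + o(1)) q^{2}/r$. A curve of bounded degree has only $O(q)$ points over $\F_{q}$. The completed local ring of $X$ at $z \in \Omega_{\p,r}$ is
\[
  B_{z} \cong W[[\xi,\eta]], \quad \text{with maximal ideal } \m_{z} = (p,\xi,\eta).
\]

Let $L/K_{\p}$ be a finite extension, with ring of integers $\OO_{L}$, maximal ideal $\m_{L}$ and ramification index $e$. A point $x \in X(L)$ amounts to a closed point $z = z(x)$ and a local $\OO_{\p}$-homomorphism $B_{z} \to \OO_{L}$. We define $\mult(x)$ by
\[
  \m_{z} \OO_{L} = \m_{L}^{\mult(x)}.
\]
Thus $1 \leq \mult(x) \leq e$. A map that is \'etale at $z(x)$ does not change $\mult(x)$.

A \emph{formal automorphism} $g$ of $X$ consists, for each $\p$, of a permutation of the closed points over $\p$ together with $\OO_{\p}$-isomorphisms $B_{gz} \to B_{z}$. It acts compatibly on $X(L)$ and on each $X(\OO_{L}/\m_{L}^{\nu})$, and it preserves degrees and multiplicities. We say that $g$ fixes $z$ \emph{strictly} if $gz = z$ and $g$ acts trivially on the residue field. In that case $g$ is given by two power series in $W[[\xi,\eta]]$ whose constant terms are divisible by $p$. Its \emph{linear part} is its Jacobian matrix modulo $\m_{z}$, an element of $\GL_{2}(\F_{q})$.

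We will use Weil's form of the Chebotarev density theorem for curves.

\begin{theorem}[\cite{Weil}]
\label{weil}
Let $Y/\F_{\p}$ be a smooth geometrically connected curve of genus $\gamma$, with $s$ geometric points at infinity. Let $\psi$ be a tame character of finite order of $\pi_{1}(Y)$ that is non-trivial on the geometric fundamental group. Then
\[
  \Big| \sum_{y \in Y(\F_{\p})} \psi(\mathrm{Frob}_{y}) \Big| \leq (2\gamma - 2 + s) \sqrt{N}.
\]
\end{theorem}

If $J/\F_{\p}$ is an abelian variety, its Lang isogeny is a geometrically connected \'etale cover with group $J(\F_{\p})$. The Frobenius element at $T \in J(\F_{\p})$ is $T$ itself (see Chapter VI of \cite{SerreAGCF}).

We also need two classical results on finite groups.

\begin{theorem}[Bochert; \cite{DM}, Theorem 5.4A]
\label{bochert}
If a $2$-transitive group of degree $m$ does not contain the alternating group, then each of its non-identity elements moves at least $m/8$ points.
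\end{theorem}

\begin{theorem}[Dickson; \cite{DDT}, Theorem 2.47]
\label{dickson}
Let $p \geq 7$. A finite subgroup of $\PGL_{2}(\overline{\F}_{p})$ with no fixed point on $\PP^{1}$ is either conjugate to $\PSL_{2}(\F')$ or $\PGL_{2}(\F')$ for a finite field $\F'$, or has order prime to $p$ and is dihedral, $A_{4}$, $S_{4}$ or $A_{5}$.
\end{theorem}

In particular, no alternating group of degree at least $7$ is a subquotient of $\GL_{2}(\F_{q})$. Recall also that $\SL_{2}(\F_{q})$ is perfect, and is contained in every non-scalar subgroup of $\GL_{2}(\F_{q})$ that it normalizes. Finally, we use Goursat's lemma in the following form. If a proper subgroup of a finite product of non-abelian finite simple groups surjects onto each factor, then its image in some pair of factors is the graph of an isomorphism.

\section{Connection between the local points of $X$ and $E$}

The ring $\OO$ acts on $E$ by $[i](x,y) = (-x,iy)$, and $[\alpha]$ multiplies the invariant differential by $\alpha$. Let $A = E \times E$. The model $X$ is obtained by blowing up $A$ along $A[2]$ and dividing by $\pm 1$. We write $[P,Q]$ for the image of a point $(P,Q) \notin A[2]$.

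Let $e_{0} = 0$, $e_{1} = (0,0)$, $e_{2} = (1,0)$ and $e_{3} = (-1,0)$ be the points of $E[2]$. Let $R_{jl}$ be the exceptional curve over $(e_{j},e_{l})$, and let $D$ be the union of these sixteen disjoint curves. The curves $E \times \{e_{l}\}$, $\{e_{j}\} \times E$ and the diagonal give smooth rational curves $F_{l}$, $G_{j}$ and $\Delta$ on $X$. We identify $F_{l}$ and $G_{j}$ with $\PP^{1}$ by the $x$-coordinate, and we put
\[
  R = R_{00}, \qquad C = F_{0}.
\]
Outside $D$, each tangent plane of $X$ is identified, up to sign, with the Lie algebra of $A$. We call this the \emph{invariant frame}. It assigns a slope in $\PP^{1}$ to each tangent line.

\begin{lemma}
\label{cyclic}
Every finite $\OO$-submodule of $E(\overline{\F}_{\p})$ is cyclic and has no $\p$-torsion.
\end{lemma}
\begin{proof}
Let $\lambda$ be a prime element of $\OO$. The kernel of $[\lambda]$ on $E(\overline{\F}_{\p})$ is a vector space over $\OO/\lambda$ with at most $\deg [\lambda] = \#(\OO/\lambda)$ elements. Hence it has dimension at most one, which gives cyclicity. If $\lambda$ generates $\p$, then $[\lambda]$ is inseparable. The inequality is then strict, so the kernel is zero.
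\end{proof}

If $B$ is a finite local $\OO_{\p}$-algebra, then $E(B)$ is a finite $\OO$-module, and so is a module over the profinite completion $\widehat{\OO}$. Therefore $\GL_{2}(\widehat{\OO})$ acts on $A(B)$, functorially in $B$. By Yoneda's lemma, it acts on the closed points of $A$ and their completed local rings. This action commutes with $-1$ and permutes the sections in $A[2]$, so it passes to the blow-up and the quotient. In this way $\GL_{2}(\widehat{\OO})$ acts on $X$ by formal automorphisms. Write
\[
  \GL_{2}(\widehat{\OO}) = H_{\p} \times H^{\p}, \qquad H_{\p} = \GL_{2}(\OO_{\p}),
\]
where $H^{\p}$ is the product of the factors at all other primes.

\begin{lemma}
\label{action}
The following hold for closed points over $\p$.
\begin{enumerate}
\item Each $h \in H_{\p}$ strictly fixes every point outside $D$, with linear part $h \bmod \p$ in the invariant frame.
\item The group $H_{\p}$ preserves each component of $D$ and induces $\PGL_{2}(\F_{\p})$ on it. A scalar $\lambda \in H_{\p}$ strictly fixes every point of $R$, and its linear part there has eigenvalues $1$ and $\lambda^{2}$.
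\item The group $H^{\p}$ fixes every $z \in R$ and acts trivially on $B_{z}$. If $\p' \ne \p$ is odd, then $H_{\p'}$ fixes every point of $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ have residue field $\kappa$. The kernel of $E(B) \to E(\kappa)$ has a filtration whose quotients are killed by $\p$. By Lemma~\ref{cyclic}, this kernel is exactly the $\p$-primary part of $E(B)$. Hence $A(B)$ is the product of $A(\kappa)$ and the points of the formal group. The group $H^{\p}$ acts only on the first factor, and $H_{\p}$ acts only on the second. This gives (1) and (3).

Let $\xi$ and $\eta$ be the parameter $-x/y$ on the two copies of $E$. Then $[-1]\xi = -\xi$ and $[\alpha] \xi = \alpha \xi + O(\xi^{3})$. The functions
\[
  u = \xi^{2}, \qquad s = \eta/\xi
\]
are coordinates along $R = \{u = 0\}$ away from $s = \infty$, and exchanging $\xi$ and $\eta$ gives the other chart. Thus $H_{\p}$ acts on $R$ by fractional linear transformations in $s$. A scalar $\lambda$ sends $(u,s)$ to $(\lambda^{2} u + O(u^{2}), s + O(u))$. The other components of $D$ are translates of $R$, and (2) follows.
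\end{proof}

We need one automorphism that does not come from $A$.

\begin{lemma}
\label{sigma}
There is an elliptic fibration $t : X \to \PP^{1}$ over $K$, with zero section $\Delta$, whose fiber at $t = 0$ has type $I_{8}$ and contains $R$ and $C$. There is an automorphism $\sigma$ of $X$ over $K$ with
\[
  \sigma(R) = C, \qquad \sigma(R_{01}) = G_{0}, \qquad \sigma(R_{20}) = G_{2}.
\]
For at least one $v \in \{0,\infty\}$, the slope $\theta(z)$ of the image under $d\sigma_{z}$ of the line of slope $v$ is a non-constant rational function of $z$.
\end{lemma}
\begin{proof}
The curves
\[
  F_{0},\ R_{00},\ G_{0},\ R_{01},\ F_{1},\ R_{21},\ G_{2},\ R_{20}
\]
form a cycle. Their sum is therefore a fiber of type $I_{8}$ of a genus one fibration, which is defined over $K$ (see Chapters 2 and 11 of \cite{Huy}). The curve $\Delta$ meets this fiber once, on $R_{00}$. The curve $R_{30}$ also meets it once, on $F_{0}$. So both are sections. Take $\Delta$ as the zero section and let $\sigma$ be translation by $R_{30}$. A translation rotates the cycle, and $\sigma$ sends $R_{00}$ to $F_{0}$. Hence it sends every curve in the list to the preceding one.

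For the last claim, work over $\C$ with linear coordinates $\xi,\eta$ on the universal cover of $A$. The lines of a fixed slope form a foliation with a local first integral $(a \xi + b \eta)^{2} = u (a + bs)^{2}$. Thus $R$ is generically a leaf of every such foliation, while $C$ is a leaf of only one. If $\theta$ were constant for both values of $v$, then $\sigma$ would carry two of these foliations to two of them. This is impossible because $\sigma(R) = C$.
\end{proof}

Let $X^{\circ}$ be the union of the smooth fibers of $t$. For a positive integer $m$, we write $[m] : X^{\circ} \to X^{\circ}$ for multiplication by $m$ on these fibers. Let $\Gamma$ be the group of formal automorphisms generated by $\GL_{2}(\widehat{\OO})$, the translations by $A[2]$, and $\sigma$.

\begin{lemma}
\label{closure}
Let $k$ and $\Sigma$ be as in Theorem~\ref{uniform}, and let $Z$ be the closure of $X(k)$ in $\prod_{w \in \Sigma} X(k_{w})$. Then $Z$ contains $\prod_{w} R(k_{w})$ and is stable under $\Gamma$. If $y \in Z$ has all its components in $X^{\circ}$, then $[m] y \in Z$.
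\end{lemma}
\begin{proof}
Weak approximation on $\PP^{1}$ shows that $Z$ contains $\prod_{w} R_{jl}(k_{w})$ for all $j$ and $l$. The statements about $\sigma$, the translations and $[m]$ hold because these maps are defined over $K$.

Let $\gamma \in \GL_{2}(\widehat{\OO})$. By continuity, it suffices to show that $\gamma x \in Z$ for $x \in X(k)$. If $x \in D$, then all components of $\gamma x$ lie on the same curve $R_{jl}$, and we are done. Otherwise $x$ is the image of a point $a \notin A[2]$, which is defined over $k$ up to sign. Choose matrices $M_{j} \in M_{2}(\OO)$ tending to $\gamma$. Then $M_{j} a$ tends to $\gamma a \notin A[2]$ at every place above $\Sigma$. For large $j$, the image of $M_{j} a$ is a point of $X(k)$, and these points tend to $\gamma x$.
\end{proof}

The next lemma finds generators of $E(\F_{q})$ in a thin set. It is an elliptic version of Davenport's theorem \cite{Dav} on primitive roots among the translates of a field generator. Covers pulled back from the Lang isogeny are used for a related purpose in \cite{KNS}.

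\begin{lemma}
\label{generator}
Let $s, s' \in \PP^{1}(\F_{q})$ have degree exactly $r$ over $\F_{\p}$, and suppose they are not conjugate. There is a $g \in \PGL_{2}(\F_{\p})$ so that $g(s)$ is the $x$-coordinate of a generator of the $\OO$-module $E(\F_{q})$, while $g(s')$ is not the $x$-coordinate of any point of $E(\F_{q})$. Moreover, $E(\F_{q})$ has $q^{1-o(1)}$ generators.
\end{lemma}
\begin{proof}
Let $m$ be the number of primes of $\OO$ dividing the annihilator of the cyclic module $E(\F_{q})$. The divisor bound gives $2^{m} = q^{o(1)} = N^{o(1)}$. The proportion $\delta$ of generators is at least $2^{-m}$, which proves the last claim.

We may assume that $s$ and $s'$ are finite. Let $s_{1},\ldots,s_{r}$ and $s_{1}',\ldots,s_{r}'$ be their conjugates. Two distinct conjugates cannot differ by an element $b \in \F_{\p}$: iterating the relevant power of Frobenius would give $rb = 0$, and $p > r$.

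For $a \in \F_{\p}$, put $g_{a}(x) = 2 + 1/(x+a)$. We have
\[
  g_{a}(x)^{3} - g_{a}(x) = \frac{h(x+a)}{(x+a)^{4}}, \qquad h(x) = x(x+1)(2x+1)(3x+1).
\]
Let $\mathcal{B} \subset \F_{p}$ be the set of four roots of $h$. Let $Y_{j}$ be the double cover of the $a$-line defined by $x(T) = g_{a}(s_{j})$, with $T \in E$. It is a copy of $E$, branched over $\mathcal{B} - s_{j}$, and these branch loci are disjoint. The fiber product $Y$ of the $Y_{j}$ is therefore a smooth geometrically connected curve of bounded genus. It descends to $\F_{\p}$ together with its map to $J = \Res_{\F_{q}/\F_{\p}} E$. Apart from $O(1)$ points above $a = \infty$, the set $Y(\F_{\p})$ consists of the pairs $(a,T) \in \F_{\p} \times E(\F_{q})$ with $x(T) = g_{a}(s)$.

We claim that the pullback of the Lang isogeny to $Y$ is geometrically connected. Over $\overline{\F}_{\p}$ we have $J = \prod Y_{j}$. Every connected finite \'etale cover of $J$ is dominated by a product of connected \'etale covers $Y_{j}' \to Y_{j}$, and we may take each $Y_{j}'$ to be Galois over the $a$-line. Galois covers of $\PP^{1}$ with disjoint branch loci are linearly disjoint, since $\PP^{1}$ is simply connected. So the fiber product of the $Y_{j}'$ over the $a$-line is connected, which proves the claim.

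Next, let $G(a) = \prod_{j} h(s_{j}' + a) \in \F_{\p}[a]$. It has $4r$ simple roots. If all of them were branch points of $Y$, then intersecting with a coset of $\F_{\p}$ would give $\mathcal{B} - s' = \mathcal{B} - s_{j}$ for some $j$. Summing the four elements would give $s' = s_{j}$, a contradiction. Hence adjoining $\sqrt{G}$ gives a ramified cover of $Y$.

Let $\chi$ be the quadratic character of $\F_{\p}$, let $\psi$ be a character of $E(\F_{q})$, and let $\epsilon \in \{0,1\}$. By the last two paragraphs and Theorem~\ref{weil},
\[
  \sum_{(a,T)} \psi(T) \chi(G(a))^{\epsilon} = O(\sqrt{N})
\]
unless $\psi = 1$ and $\epsilon = 0$. In that case the sum is $N + O(\sqrt{N})$. Now apply inclusion--exclusion over the $m$ maximal submodules of $E(\F_{q})$. The number of pairs $(a,T)$ with $T$ a generator and $\chi(G(a)) = -1$ is
\[
  \delta N/2 + O(2^{m} \sqrt{N}),
\]
which is positive for large $p$. Since $G(a)$ is the norm of $h(s'+a)$, the latter is a non-square in $\F_{q}$ for such a pair. We take $g = g_{a}$.
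\end{proof}

\section{Permutation representations}

We first determine the action of $\Gamma$ on closed points.

\begin{lemma}
\label{twotrans}
For $r \leq d$, the group $\Gamma$ is $2$-transitive on $\Omega = \Omega_{\p,r}$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{action} and~\ref{sigma}, the group $\sigma H_{\p} \sigma^{-1}$ fixes all points outside $\sigma(D)$, and it induces $\PGL_{2}(\F_{\p})$ on each of $C$, $G_{0}$ and $G_{2}$. Let $\Gamma'$ be the group generated by $\sigma H_{\p} \sigma^{-1}$ and $H^{\p}$.

By Lemma~\ref{generator}, $\Gamma'$ moves any point of $\Omega \cap C$ to a point $[T,0]$ with $T$ a generator of $E(\F_{q})$. Diagonal matrices in $H^{\p}$ permute these points transitively. If $[P,Q] \in \Omega \setminus D$, Lemma~\ref{cyclic} gives $(P,Q) = (\alpha T, \beta T)$ for some point $T$ and some $\alpha, \beta \in \OO$. A matrix in $\SL_{2}(\OO)$ makes the second coordinate zero. Its component in $H^{\p}$ has the same effect, and so moves $[P,Q]$ into $C$. Thus one orbit of $\Gamma'$ contains both $\Omega \setminus D$ and $\Omega \cap C$. A point of $D$ is moved to $R$ by a translation, and then to $C$ by $\sigma$. Hence $\Gamma$ is transitive.

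The curve $R$ is not a component of $\sigma(D)$, because it meets the component $C$ and the components are disjoint. So we can choose $z_{0} \in \Omega \cap R$ outside $\sigma(D)$. This point is fixed by $\Gamma'$. Its stabilizer in $\Gamma$ therefore has an orbit that omits at most $16(q+1)$ points, all on $D$. It remains to show that each $z \in \Omega \cap D$ other than $z_{0}$ has more than $16(q+1)$ images under this stabilizer. In doing so we may replace $(z_{0},z)$ by any of its images under $\Gamma$.

Suppose first that $z \notin R$. We have $A[2] \cong (\OO/2)^{2}$, and the two non-zero orbits of $\GL_{2}(\OO/2)$ contain $(e_{0},e_{1})$ and $(e_{2},e_{0})$. Using $H^{\p}$ and then $\sigma$, we may assume that $z_{0} \in C$ and $z \in G_{j}$, with $j = 0$ or $2$. By Lemma~\ref{generator}, we may also assume that $z = [e_{j},T]$ with $T$ a generator. The maps
\[
  (P,Q) \mapsto (P + \alpha Q, \beta Q), \qquad \alpha \in \OO, \quad \beta \in \widehat{\OO}^{\times},
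\]
fix $C$ pointwise, and they give $q^{2-o(1)}$ images of $z$.

Suppose now that $z \in R$. After applying $\sigma$ and Lemma~\ref{generator}, we may assume that $z = [T,0]$ and $z_{0} = [T',0]$. Here $T$ generates $E(\F_{q})$, and the $q$-power Frobenius sends $T'$ to $-T'$. This Frobenius acts on the cyclic module $E(\F_{q^{2}})$ as some $\mu \in \OO$. Elementary matrices with off-diagonal entry in $(\mu+1)\OO$ fix $z_{0}$. Two such matrices send $z$ to
\[
  [T + 4 \alpha \beta T,\ 2 \beta T], \qquad \alpha, \beta \in \OO.
\]
Letting $\beta T$ run through the generators, we again get $q^{2-o(1)}$ images.
\end{proof}

\begin{theorem}
\label{alt}
For any finite set of pairs $(\p,r)$ with $r \leq d$, the permutation group induced by $\Gamma$ on the union of the sets $\Omega_{\p,r}$ contains $\prod \Alt(\Omega_{\p,r})$.
\end{theorem}
\begin{proof}
Let $\Omega = \Omega_{\p,r}$ and let $h = \begin{bmatrix} 1 & 0 \\ 1 & 1 \end{bmatrix} \in H_{\p}$. It acts on $R$ by $s \mapsto s+1$. We saw that $s$ and $s+1$ are not conjugate, so $h$ acts non-trivially on $\Omega$. It moves at most $16(q+1) = O(\sqrt{\# \Omega})$ points. By Lemma~\ref{twotrans} and Theorem~\ref{bochert}, the image of $\Gamma$ contains $\Alt(\Omega)$.

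Suppose the theorem is false, and apply Goursat's lemma to the commutator subgroup of $\Gamma$. We obtain a bijection between two different sets $\Omega = \Omega_{\p,r}$ and $\Omega' = \Omega_{\p',r'}$ that is equivariant for this subgroup. It is then equivariant for $\Gamma$, since an alternating group has trivial centralizer in the symmetric group. The two sets have the same size, so $\p \ne \p'$.

We compare the two actions of $h$. On $\Omega'$ it fixes the points of $D$ and sends $[P,Q]$ to $[P,Q + P_{\p}]$, where $P_{\p}$ is the $\p$-primary component of $P$. Put $q' = (\# \F_{\p'})^{r'}$, and let $E^{\pm}$ be the modules on which the $q'$-power Frobenius acts by $\pm 1$. Each has $q' + O(\sqrt{q'})$ elements. The points of $X(\F_{q'})$ outside $D$ are the $[P,Q]$ with $P$ and $Q$ both in $E^{+}$ or both in $E^{-}$.

If neither module has $\p$-torsion, then $h$ acts trivially on $\Omega'$. Otherwise, one of them contains $\gg q'$ points $P$ for which $P_{\p} \ne 0$, $2P \ne 0$, and $x(P)$ has degree exactly $r'$. For any $Q$ in the same module, $[P,Q]$ and $[P,Q+P_{\p}]$ then have degree $r'$ and are not conjugate. So $h$ moves $\gg \# \Omega'$ points. Both alternatives contradict the behavior of $h$ on $\Omega$.
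\end{proof}

Thus, finitely many distinct closed points of degree at most $d$, with at most $d$ over each prime, can be moved simultaneously to any distinct points of the same degrees over the same primes. We turn to the action inside a residue disc.

\begin{lemma}
\label{three}
Let $z \in \Omega_{\p,r}$ with $r \leq d$. Among the elements of $\Gamma$ that fix $z$ strictly, there are
\begin{enumerate}
\item elements with any prescribed linear part in $\SL_{2}(\F_{q})$;
\item an element whose expansion modulo $p$ is $(\xi,\eta) + \Phi(\xi,\eta) + \cdots$, where $\Phi$ is a non-zero homogeneous quadratic vector field of divergence zero;
\item an element congruent to $(\xi,\eta) + pb$ modulo $p \m_{z} + \m_{z}^{d+2}$, for some non-zero $b \in \F_{q}^{2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
These statements do not depend on the coordinates. A change of coordinates transforms $\Phi$ and $b$ through its linear part. By transitivity, we may choose $z$ separately for each statement.

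(1) Let $z \in X(\F_{q})$ be a point of degree $r$ outside $D$. Let $\Lambda_{z} \subseteq \PGL_{2}(\F_{q})$ be the image of its stabilizer, in the invariant frame. It contains $\PGL_{2}(\F_{\p})$ by Lemma~\ref{action}. By Theorem~\ref{dickson}, it is conjugate to $\PSL_{2}(\F')$ or $\PGL_{2}(\F')$. Transitivity shows that $\F'$ is independent of $z$.

The fixed points of the elements of order $p$ in $\Lambda_{z}$ form a fractional linear image of $\PP^{1}(\F')$. This set contains $0$, $1$ and $\infty$, so it equals $\PP^{1}(\F')$, and $\F' \subseteq \F_{q}$. If also $\sigma z \notin D$, then $d\sigma_{z}$ conjugates $\Lambda_{z}$ to $\Lambda_{\sigma z}$, and so preserves $\PP^{1}(\F')$. Hence the function $\theta$ of Lemma~\ref{sigma} takes values in $\PP^{1}(\F')$ at $(1+o(1)) q^{2}$ points. Each of its fibers has $O(q)$ points, so $\# \F' \gg q$. This forces $\F' = \F_{q}$, and taking commutators proves (1).

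(2) Choose $z$ outside $D \cup \sigma^{-1}(D)$ so that $\theta$ is regular at $z$ and $d\theta_{z} \ne 0$. At $z$ and $\sigma z$, use the coordinates obtained by translating the parameters $\xi,\eta$ of Lemma~\ref{action}. In these coordinates the element $\iota = -1$ of $H_{\p}$ acts by negation. The coordinate frame agrees with the invariant frame up to terms of degree two.

Write $\sigma = M + \Psi + \cdots$ modulo $p$, with $M$ linear and $\Psi$ quadratic. Since $d\theta_{z} \ne 0$, we have $\Psi \ne 0$. Substitution gives
\[
  \iota \sigma^{-1} \iota \sigma = \mathrm{id} + 2 M^{-1} \Psi + \cdots.
\]
This element preserves the regular $2$-form on $X$, because $\iota$ preserves it and $\sigma$ multiplies it by a constant. So its quadratic term has divergence zero.

(3) Choose $z \in R$ with $s \ne \infty$, and consider $(P,Q) \mapsto (P,Q + pP)$. In the formal group we have $[p] \xi \equiv p \xi \pmod{(p \xi^{2}, \xi^{p})}$ (Corollary IV.4.4 of \cite{Silverman}). Our automorphism therefore fixes $u$, and sends $s$ to $s + p$ modulo $(pu, u^{(p-1)/2})$. This proves (3), since $(p-1)/2 \geq d+2$.
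\end{proof}

Now fix distinct closed points $z_{1}, \ldots, z_{m}$ of degree at most $d$, with at most $d$ over each prime. Say $z_{1} \in \Omega_{\p,r}$. Fix also an integer $\nu \geq 1$. Let $\NN$ be the group of elements of $\Gamma$ that fix $z_{1}$ strictly and, for each $j \geq 2$, fix $z_{j}$ and act trivially on $B_{z_{j}}/\m_{z_{j}}^{\nu}$.

\begin{lemma}
\label{decouple}
For $z = z_{1}$, the elements in Lemma~\ref{three} can be chosen in $\NN$. In part (3), every $b \in \F_{q}^{2}$ occurs.
\end{lemma}
\begin{proof}
Let $\Gamma_{0}$ be the group of elements that fix $z_{1}$ strictly and fix the closed points $z_{2},\ldots,z_{m}$. Then $\NN$ is normal in $\Gamma_{0}$.

We first find the required elements in $\Gamma_{0}$. Let $\Gamma_{1}$ be the stabilizer of $z_{1}$, and let $\Gamma_{2}$ be the kernel of its action on $B_{z_{1}}/\m_{z_{1}}^{d+2}$. The quotient $\Gamma_{1}/\Gamma_{2}$ has a normal series whose factors are a cyclic group, a subgroup of $\GL_{2}(\F_{q})$, and a $p$-group. So it has no alternating subquotient of degree at least $7$. By Theorem~\ref{alt}, $\Gamma_{1}$ induces all of $\prod \Alt(\Omega \setminus \{z_{1}\})$, where $\Omega$ runs through the sets $\Omega_{\p',r'}$ containing some $z_{j}$. The image of the normal subgroup $\Gamma_{2}$ must therefore contain each of these simple factors. Hence any element that fixes $z_{1}$ strictly can be multiplied by an element of $\Gamma_{2}$ so that it lies in $\Gamma_{0}$. This does not affect the properties in Lemma~\ref{three}.

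Let $\Gamma_{3}$ be the normal subgroup of $\Gamma_{0}$ whose elements fix each $z_{j}$, $j \geq 2$, strictly and with scalar linear part. We claim that some element of $\Gamma_{3}$ has non-scalar linear part at $z_{1}$. By Theorem~\ref{alt}, we may conjugate so that $z_{1} \in R$, the other points over $\p$ lie outside $D$, and the points over other primes lie on $R$. By Lemma~\ref{action}, any scalar $\lambda \in H_{\p}$ with $\lambda^{2} \not\equiv 1 \pmod{\p}$ then has this property.

The linear parts of $\Gamma_{3}$ at $z_{1}$ thus form a non-scalar group normalized by $\SL_{2}(\F_{q})$. This group contains $\SL_{2}(\F_{q})$. On the other hand, $\Gamma_{3}$ acts on $\prod_{j \geq 2} B_{z_{j}}/\m_{z_{j}}^{\nu}$ through a solvable group. So some term of its derived series lies in $\NN$. Since $\SL_{2}(\F_{q})$ is perfect, part (1) holds for $\NN$.

Choose $h \in \NN$ with linear part $-1$. If $g \in \Gamma_{0}$ is as in part (2) or (3), then $hgh^{-1}g^{-1} \in \NN$ has the same form, with $-2\Phi$ or $-2b$ in place of $\Phi$ or $b$. Finally, the vectors $b$ that occur in $\NN$ form a non-zero additive group stable under $\SL_{2}(\F_{q})$. This group is all of $\F_{q}^{2}$.
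\end{proof}

We call the elements in part (3) \emph{shifts}. Let $L/K_{\p}$ have residue field $\F_{q}$ and ramification index $e \leq d$. Fix a point of $X(\F_{q})$ above $z_{1}$, and any coordinates $\xi,\eta$ there. The points of $X(L)$ that reduce to it form a disc, which we identify with $\m_{L} \times \m_{L}$.

\begin{theorem}
\label{local}
Let $x$ be a point of this disc, and let $a = \mult(x)$.
\begin{enumerate}
\item The orbit $\NN x$ meets every non-zero class in $(\m_{L}^{a}/\m_{L}^{a+1})^{\oplus 2}$.
\item If $a = 1$, then $\NN x$ is dense in the set of points of the disc with multiplicity one.
\end{enumerate}
\end{theorem}
\begin{proof}
If $a < e$, then the class of $x$ in $(\m_{L}^{a}/\m_{L}^{a+1})^{\oplus 2}$ is non-zero. Elements of $\NN$ act on it through their linear parts, and $\SL_{2}(\F_{q})$ is transitive on non-zero vectors. If $a = e$, then shifts move $x$ into every class, including zero. This proves (1), and it proves (2) modulo $\m_{L}^{2}$. To finish (2) by successive approximation, it is enough to prove the following for each $j \geq 2$ and each $x$ of multiplicity one:
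\begin{equation}
\label{step}
  \text{for all } b \in (\m_{L}^{j})^{\oplus 2}, \text{ some } g \in \NN \text{ has } gx \equiv x + b \pmod{\m_{L}^{j+1}}.
\end{equation}

Give $\xi$ and $\eta$ weight $1$, and give $p$ weight $e$. Let $I_{j} \subset W[[\xi,\eta]]$ be the ideal generated by the monomials of weight at least $j$. The associated graded ring is $\F_{q}[\varpi,\xi,\eta]$, where $\varpi$ is the class of $p$. An element of $\NN$ acts on this ring by its linear part, followed when $e = 1$ by a translation of $(\xi,\eta)$ by a multiple of $\varpi$.

Suppose that $j \geq 2$ and that $g \in \NN$ changes $\xi$ and $\eta$ by elements of $I_{j}$. Then $\delta = g^{*} - 1$ raises weights by at least $j-1$. It induces a vector field in $\partial_{\xi}$ and $\partial_{\eta}$ with coefficients of weight $j$. Evaluating this field at $x$, with $\varpi = p$, gives $gx - x$ modulo $\m_{L}^{j+1}$. Let $\n_{j}$ be the additive group of fields that arise in this way. It is stable under conjugation by $\NN$, and taking commutators gives $[\n_{j},\n_{l}] \subseteq \n_{j+l-1}$. Also,
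\[
  (g^{p})^{*} - 1 = p \delta + \binom{p}{2} \delta^{2} + \cdots + \delta^{p}.
\]
Since $(p-1)(j-1) > e$, the first term has the lowest weight. Hence $\varpi \n_{j} \subseteq \n_{j+e}$.

Take an element of $\NN$ as in Lemma~\ref{three}(2). After composing it with a shift, we may assume that its constant term is divisible by $p^{2}$. It then gives an element of $\n_{2}$. This element equals $\Phi$ if $e \geq 2$, and it is congruent to $\Phi$ modulo $\varpi$ if $e = 1$.

Suppose that $e = 1$. Conjugation by shifts translates the variables. Taking differences twice, we find that $\n_{2}$ contains $\varpi^{2}$ times each value of the polarization of $\Phi$. Some value is non-zero. Using $\SL_{2}(\F_{q})$ and multiplication by $\varpi$, we get $\varpi^{j} \F_{q}^{2} \subseteq \n_{j}$ for all $j \geq 2$. This proves \eqref{step} in this case.

Suppose that $e \geq 2$. Quadratic fields of divergence zero correspond, equivariantly for $\SL_{2}$, to their Hamiltonians, which are binary cubic forms. A non-zero additive group of cubic forms stable under $\SL_{2}(\F_{q})$ contains a non-zero form fixed by the $p$-group of substitutions $\eta \mapsto \eta + \alpha \xi$. Such a form is a multiple of $\xi^{3}$. Diagonal matrices multiply it by arbitrary non-zero cubes, and cubes generate $\F_{q}$ additively. Hence $\n_{2}$ contains $\F_{q}\, \xi^{2} \partial_{\eta}$. Since cubes of linear forms span all cubic forms, $\n_{2}$ contains every quadratic field of divergence zero. Now
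\[
  [\xi^{2} \partial_{\xi} - 2 \xi \eta\, \partial_{\eta},\ \xi^{j} \partial_{\eta}] = (j+2)\, \xi^{j+1} \partial_{\eta},
\]
and $p > e+2$. So $\n_{j}$ contains $\F_{q}\, \xi^{j} \partial_{\eta}$ for $2 \leq j \leq e+1$. By conjugation, it contains $\F_{q}\, \lambda^{j} \partial_{v}$ whenever $\lambda$ is a non-zero linear form and $\lambda(v) = 0$.

The class of $x$ modulo $\m_{L}^{2}$ is non-zero. Choose two non-proportional forms $\lambda$ that do not vanish on it. The values at $x$ of the corresponding fields add up to all of $(\m_{L}^{j}/\m_{L}^{j+1})^{\oplus 2}$. This proves \eqref{step} for $2 \leq j \leq e+1$, and multiplication by powers of $\varpi$ proves it for all $j \geq 2$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We first prove Theorem~\ref{uniform}. Let $k$, $\Sigma$ and $Z$ be as in Lemma~\ref{closure}. By a \emph{tuple} we mean a point $x = (x_{w})$ of $\prod_{w \in \Sigma} X(k_{w})$. At most $d$ places of $\Sigma$ lie over each $\p$, and their residue degrees and ramification indices over $K$ are at most $d$.

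Call $w$ \emph{isolated} in $x$ if the degree of $z(x_{w})$ equals the residue degree of $w$ over $K$, and $z(x_{w}) \ne z(x_{v})$ for all $v \ne w$. This property is preserved by $\Gamma$.

\begin{theorem}
\label{good}
Suppose that every $w \in \Sigma$ is isolated in $x$ and has $\mult(x_{w}) = 1$. Then $x \in Z$.
\end{theorem}
\begin{proof}
By Theorem~\ref{alt} and Lemma~\ref{closure}, we may assume that every $z(x_{w})$ lies on $R$. Choose $x_{w}' \in R(k_{w})$ of multiplicity one with the same reduction as $x_{w}$. For example, add a uniformizer to an unramified lift of its coordinate on $R$. Then $x' \in Z$.

Fix $\nu \geq 1$. By Theorem~\ref{local}(2), we can move $x_{w}'$ so that it becomes congruent to $x_{w}$ modulo $\m_{k_{w}}^{\nu}$, without changing the other components to this precision. Doing this for each $w$ in turn gives a point of $\Gamma x' \subseteq Z$ that is congruent to $x$ at every place. Since $\nu$ is arbitrary and $Z$ is closed, $x \in Z$.
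\end{proof}

We now reduce an arbitrary tuple to this case. The first step makes a place isolated, using the action of Frobenius on the torsion points of the fibers of $t$.

\begin{lemma}
\label{separate}
Let $x$ be a tuple and let $w \in \Sigma$. There is a tuple $y$, with the same multiplicities as $x$, so that $y \in Z$ implies $x \in Z$. The place $w$ is isolated in $y$, and so is every place that is isolated in $x$.
\end{lemma}
\begin{proof}
The fibration $t$ has a multiplicative fiber, so its $j$-invariant is non-constant. Its geometric monodromy group therefore has finite index in $\SL_{2}(\Z)$, and surjects onto $\SL_{2}(\F_{\ell})$ for all large primes $\ell$. Fix such a prime with $\ell \equiv 1 \pmod{d!}$. It depends only on $d$, and we take $c > \ell$. The points of exact order $\ell$ on the smooth fibers form a smooth geometrically connected curve $\mathcal{T}$, on which $\F_{\ell}^{\times}$ acts.

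Let $z(x_{w}) \in \Omega_{\p,r}$, and let $f$ be the residue degree of $w$ over $K$. Then $r$ divides $f$. Choose $\alpha \in \F_{\ell}^{\times}$ of order $f/r$. The points $P \in \mathcal{T}(\overline{\F}_{\p})$ with $\mathrm{Frob}_{q}(P) = \alpha P$ are the $\F_{q}$-points of a twist of $\mathcal{T}$. By the Weil bound there are $q + O(\sqrt{q})$ of them. So we can choose one for which $t(P) \in \F_{q}$ has degree exactly $r$. The point $P$ then has degree exactly $f$ over $\F_{\p}$.

By Theorem~\ref{alt}, we may assume that all the points $z(x_{v})$ lie on $\Delta$, in smooth fibers, and that $z(x_{w})$ is the origin of the fiber containing $P$. Replacing $P$ by a conjugate, we may assume that $x_{w}$ reduces to $[\ell] P$. The map $[\ell]$ is \'etale over these points. By Hensel's lemma, we can solve $[\ell] y_{v} = x_{v}$ so that $y_{w}$ reduces to $P$, and $y_{v}$ has the same reduction as $x_{v}$ for $v \ne w$.

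Multiplicities are unchanged because $[\ell]$ is \'etale. Since $P \notin \Delta$, the place $w$ is isolated in $y$, and isolated places remain isolated. Lemma~\ref{closure} completes the proof.
\end{proof}

An \'etale map cannot lower a multiplicity. For this we use the indeterminacy of $[a]$ at the node $o = R \cap C$ of the fiber $t = 0$. Choose local equations $\tau$ and $\tau'$ for the two branches at $o$, with $t = \tau \tau'$.

\begin{lemma}
\label{node}
Let $2 \leq a \leq d$, and let $L/K_{\p}$ be a finite extension with uniformizer $\pi$ and residue field $\F_{q}$, where $r \leq d$. There are a smooth point $z \in X(\F_{q})$ of the fiber $t = 0$, of degree exactly $r$, and an element $\rho_{0} \in \F_{q}^{\times}$, with the following property. If $x \in X(L)$ reduces to $z$ and
\[
  t(x) \equiv \rho_{0} \pi^{a} \pmod{\pi^{a+1}},
\]
then $x = [a] y$ for some $y \in X^{\circ}(L)$ with $\mult(y) = 1$.
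\end{lemma}
\begin{proof}
We begin over $K$. Let $X_{o}$ be a neighborhood of $o$ on which $(\tau,\tau')$ is \'etale and vanishes only at $o$. Define
\[
  U = \{ (y,\rho) \in X_{o} \times \mathbb{G}_{m} : \tau'(y) = \tau(y)^{a-1} \rho \},
\]
and let $\beta : U \to X$ be the projection. Then $(\tau,\rho)$ are \'etale coordinates on $U$, and $t = \tau^{a} \rho$. The curve $U_{0} = \{\tau = 0\}$ is $\{o\} \times \mathbb{G}_{m}$. Let $\alpha$ be the rational map $[a] \circ \beta$.

The local ring of $U$ along $U_{0}$ is a discrete valuation ring in which $t$ has valuation $a$. Over it, the generic fiber of $t$ has reduction of type $I_{8a}$. By the theory of the Tate curve (see Chapter V of \cite{SilvermanAdv}), the component group is $\Z/8a\Z$, and the eight original components form the subgroup $a\Z/8a\Z$. So $a$ times any point reduces to a smooth point of the original fiber. Thus $\alpha$ is defined at the generic point of $U_{0}$ and maps it into the smooth locus of the fiber $t = 0$.

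Shrink $U$ around a general point of $U_{0}$. We may assume that $\beta(U \setminus U_{0}) \subseteq X^{\circ}$, and that $\alpha$ is a morphism into an open set with \'etale coordinates $(t,\zeta)$. We also write $\zeta$ for $\zeta \circ \alpha$. Let $\omega$ be a non-zero regular $2$-form on $X$. Up to units,
\[
  \beta^{*} \omega = \tau^{a-1}\, d\tau \wedge d\rho, \qquad
  \alpha^{*} \omega = \tau^{a-1} \left( a \rho \frac{\partial \zeta}{\partial \rho} - \tau \frac{\partial \zeta}{\partial \tau} \right) d\tau \wedge d\rho.
\]
Since $[a]^{*} \omega = a \omega$, it follows that $\partial \zeta/\partial \rho$ does not vanish on $U_{0}$. In particular, $\alpha$ is non-constant on $U_{0}$. All of this depends only on $a$, and so it persists modulo $\p$.

The curve $U_{0}$ has $q + O(1)$ points over $\F_{q}$, and the restriction of $\alpha$ to it has bounded degree. Hence there is a point $(o,\rho_{0}) \in U_{0}(\F_{q})$ whose image $z$ has degree exactly $r$. Given $x$ as in the statement, we seek a lift of this point to $U(\OO_{L})$ with $\tau = \pi \kappa$. The equations are
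\[
  \kappa^{a} \rho = t(x)/\pi^{a}, \qquad \zeta(\pi \kappa, \rho) = \zeta(x).
\]
Modulo $\pi$ they have the solution $(\kappa,\rho) = (1,\rho_{0})$. The Jacobian determinant there is $a \rho_{0}\, \partial \zeta/\partial \rho \ne 0$, so Hensel's lemma gives a solution in $\OO_{L}$. Its image $y$ under $\beta$ satisfies $[a] y = x$. The point $y$ reduces to $o$ and $\tau(y)$ is a uniformizer, so $\mult(y) = 1$.
\end{proof}

\begin{lemma}
\label{resolve}
Suppose that $w$ is isolated in $x$ and $\mult(x_{w}) = a \geq 2$. There is a tuple $y$, with $\mult(y_{w}) = 1$ and $\mult(y_{v}) = \mult(x_{v})$ for $v \ne w$, so that $y \in Z$ implies $x \in Z$.
\end{lemma}
\begin{proof}
Take $z$ and $\rho_{0}$ from Lemma~\ref{node}, with $L = k_{w}$. By Theorem~\ref{alt}, we may assume that $z(x_{w})$ is the closed point below $z$, and that all other $z(x_{v})$ lie on $\Delta$, in smooth fibers. The proof of Lemma~\ref{node} applies equally to every conjugate of $(z,\rho_{0})$. So we may assume that $x_{w}$ reduces to $z$.

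The function $t$ is part of a coordinate system at $z$. By Theorem~\ref{local}(1), we may arrange that $t(x_{w}) \equiv \rho_{0} \pi^{a} \pmod{\pi^{a+1}}$ without moving the other closed points. Lemma~\ref{node} then gives $y_{w}$ of multiplicity one with $[a] y_{w} = x_{w}$. For $v \ne w$, the map $[a]$ fixes the reduction of $x_{v}$ and is \'etale there. So $x_{v} = [a] y_{v}$ for some $y_{v}$ of the same multiplicity. Now apply Lemma~\ref{closure}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Let $x$ be any tuple. If $\mult(x_{w}) \geq 2$ for some $w$, apply Lemma~\ref{separate} and then Lemma~\ref{resolve} at $w$. This lowers the number of such places by one. After finitely many steps, all multiplicities equal one. Now apply Lemma~\ref{separate} at each place in turn. The resulting tuple lies in $Z$ by Theorem~\ref{good}, and hence $x \in Z$.
\end{proof}

The passage to Hilbert schemes is standard (compare \cite{ChenZhang}).

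\begin{proof}[Proof of Theorem~\ref{main}]
Put $d = n [k:K]$. Let $S$ consist of the archimedean places of $k$ and the places of residue characteristic at most $c(d)$. Let $\Sigma$ be a finite set of places disjoint from $S$. For each $v \in \Sigma$, let $\mathcal{U}_{v} \subseteq X^{[n]}(k_{v})$ be a non-empty open set.

The variety $X^{[n]}$ is smooth and geometrically irreducible, so $\mathcal{U}_{v}$ is Zariski dense in it. In particular, $\mathcal{U}_{v}$ contains a reduced subscheme. This is a closed immersion $x_{v} : \mathrm{Spec}\, L_{v} \to X_{k_{v}}$, where $L_{v}$ is an \'etale $k_{v}$-algebra of degree $n$.

Write $L_{v} = k_{v}[T]/(f_{v})$ with $f_{v}$ monic. Choose a monic $f \in k[T]$ of degree $n$ that is close to every $f_{v}$ and is Eisenstein at one further place. Then $k' = k[T]/(f)$ is a field with $[k':K] = d$. By Krasner's lemma, $k' \otimes_{k} k_{v} \cong L_{v}$ for all $v \in \Sigma$.

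Let $V = \Res_{k'/k} X_{k'}$, so that $V(k) = X(k')$ and $V(k_{v}) = \prod_{w \mid v} X(k_{w}')$. The points of $V$ that define closed immersions form a Zariski open subset $V^{\circ}$. Taking the image of the immersion gives a morphism $V^{\circ} \to X^{[n]}$. The preimage of $\mathcal{U}_{v}$ is open in $V(k_{v})$, and it contains $x_{v}$. By Theorem~\ref{uniform} applied to $k'$, some point of $V(k)$ lies in all these preimages. Its image is a point of $X^{[n]}(k)$ lying in every $\mathcal{U}_{v}$, as required.
\end{proof}

\end{document}
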